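\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sm}{\setminus}
\newcommand{\hmin}{h_{\min}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\begin{document}
\title[Rotation sets and finite entropy]{Most convex shapes are not rotation sets\\ of torus diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

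\begin{abstract}
We show that a generic planar convex body has no affine image which is the rotation set of a diffeomorphism of the two-torus, or of any homeomorphism with finite entropy. We also prove a Liouville inequality for the boundary of such rotation sets, which excludes generic round disks as well as explicit ones. Both results rely on a compactness theorem: the least entropy compatible with a given convex body is lower semicontinuous, and when finite it is attained by a quasiconformal map.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity, and let $F$ be a lift of $f$ to $\R^2$. The rotation set $\rho(F)$ of Misiurewicz and Ziemian \cite{MZ89} is formed by the limits of the mean displacements $(F^{n_k}(z_k)-z_k)/n_k$, where $z_k\in\R^2$ and $n_k\to\infty$. It is compact and convex. Much is known about the dynamics when it is a \emph{convex body}, that is, when it has nonempty interior. Its interior rational points are then realized by periodic orbits \cite{F89}, and the entropy is positive \cite{LM91}. Guelman, Koropecki and Tal \cite{GKT} showed that if the origin is an interior point, then transitivity passes from $f$ to $F$.

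This article deals with a basic question behind these results: which convex bodies occur? Kwapisz realized every polygon with rational vertices by a $C^\infty$ diffeomorphism \cite{Kw92}, so the rotation sets of diffeomorphisms are dense among convex bodies. Examples with infinitely many extreme points were found in \cite{Kw95} and \cite{BCH}. In the other direction, Le Calvez and Tal \cite{LT} proved that the boundary of a rotation set never contains a segment of irrational slope with a rational point in its interior. This obstruction concerns the position of a set rather than its shape, and it says nothing about strictly convex sets. In particular it does not bear on the well-known question of whether a round disk can be the rotation set of a diffeomorphism (see \cite{PBC} for a recent account).

Our main result is that most shapes do not occur for diffeomorphisms, in any position and at any scale. Let $\cK$ be the space of convex bodies of $\R^2$ with the Hausdorff metric, which is a Baire space. Recall that $C^1$ diffeomorphisms have finite topological entropy.

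\begin{theorem}\label{th:generic}
There is a residual set of bodies $K\in\cK$ such that no affine image of $K$ is the rotation set of a homeomorphism with finite topological entropy.
\end{theorem}

Here and below, affine maps are invertible. A generic convex body is strictly convex and has $C^1$ boundary \cite{Klee}, so there are shapes of this kind which no diffeomorphism realizes. For a given shape, such as the disk, we obtain an explicit arithmetic restriction. A rational point can be extremely close to the boundary only where the tangent is extremely close to a rational direction.

\begin{theorem}\label{th:liouville}
Let $K\in\cK$ be the rotation set of a homeomorphism with finite topological entropy. Then there is $C>0$ with the following property. Let $w\in\partial K$ be a point with a unique supporting line, let $t$ be a unit normal at $w$, and let $p\in\Z^2$ and $q\geq1$ be integral.
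\begin{enumerate}
\item If $w=p/q$, then $\langle m,t\rangle=0$ for some $m\in\Z^2$ with $0<\norm{m}\leq e^{Cq}$.
\item If $w$ belongs to a closed disk of radius $r$ contained in $K$, then there is $m\in\Z^2$ such that
$$0<\norm{m}\leq e^{Cq}\quad\text{and}\quad \abs{\langle m,t\rangle}\leq e^{Cq}\left(\frac{\norm{w-p/q}}{r}\right)^{1/2}.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:disks}
None of the following sets is the rotation set of a homeomorphism with finite entropy, nor, therefore, of a diffeomorphism:
\begin{enumerate}
\item the image of any given convex body under a generic rigid motion;
\item a generic translate of any given strictly convex body, for instance of a round disk;
\item the disk of radius $1$ centered at $(\beta,0)-\frac{1}{\sqrt3}(1,\sqrt2)$, where $\beta=\sum_{k\geq 1}1/a_k$, $a_1=2$ and $a_{k+1}=2^{a_k^2}$.
\end{enumerate}
\end{corollary}

Since $\beta$ is transcendental, the last disk has no rational point on its boundary. We do not decide whether the disks that satisfy the conclusion of theorem \ref{th:liouville} are rotation sets of diffeomorphisms, and we do not study realization with infinite entropy.

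The source of both theorems is a solution of the extremal problem for entropy with a prescribed rotation set. For $K\in\cK$, let $\hmin(K)$ be the infimum of the entropies of the homeomorphisms having a lift with rotation set $K$, with $\inf\emptyset=\infty$.

\begin{theorem}\label{th:least}
For $K\in\cK$ and $0\leq h<\infty$, the following are equivalent.
\begin{enumerate}
\item $K$ is the rotation set of a homeomorphism with entropy at most $h$.
\item $K$ is the Hausdorff limit of rotation sets of homeomorphisms whose entropies $h_n$ satisfy $\liminf h_n\leq h$.
\item $K$ is the rotation set of a homeomorphism which is $e^{2h}$-quasiconformal for some flat metric on $\T^2$.
\end{enumerate}
In particular $\hmin$ is lower semicontinuous on $\cK$, and it is attained whenever it is finite.
\end{theorem}

Kwapisz bounded the entropy from below in terms of the size of the rotation set \cite{Kw93}. Theorems \ref{th:generic} and \ref{th:least} show that there is no corresponding upper bound for $\hmin$, even among rational polygons: for every $h$, the bodies with $\hmin>h$ form an open and dense set. We also note that, by passing to the factor built by Garc\'\i a-Sassi and Tal \cite{GT}, a finite $\hmin(K)$ is attained by a topologically mixing area-preserving map. By \cite{GKT}, its lift is transitive if the origin is interior to $K$.

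To prove theorem \ref{th:least} we replace each map by a pseudo-Anosov model, as Llibre and MacKay do \cite{LM91}, and regard the model as a quasiconformal map, following Bers \cite{Bers} (compare \cite{KwT} for rotation sets). The number of punctures is unbounded, but the rotation set prevents the underlying tori from degenerating, so the models form a normal family. The obstructions come from a separate, planar argument. The bounded deviation theorem of \cite{LT} provides a family of barriers parallel to each supporting line, and we show that orbits travelling along these barriers cannot overtake one another at finely interleaved levels. Section 2 collects the results that we quote. In section 3, theorem \ref{th:generic} is deduced from theorem \ref{th:least} and a statement about corners, theorem \ref{th:corners}, and these two are then proved. Section 4 contains the proofs of theorem \ref{th:liouville} and corollary \ref{co:disks}.

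\section{Notations and preliminary results}

Let $\cH$ be the group of homeomorphisms of $\R^2$ that commute with the integer translations, with the uniform topology. Its elements are the lifts of the torus homeomorphisms homotopic to the identity. For $F\in\cH$ we write $h(F)$ for the topological entropy of the induced map of $\T^2$. Both $h$ and $\rho$ are invariant under conjugacy in $\cH$. The standard Euclidean norm is denoted by $\norm{\cdot}$.

A vector $v\in\R^2$ is \emph{totally irrational} if $1$ and its two coordinates are linearly independent over $\Q$. In that case $\{nv+m: n\in\N,\, m\in\Z^2\}$ is dense in $\R^2$. A \emph{corner} of a convex body is a boundary point with more than one supporting line. Corners are extreme points, and there are at most countably many of them.

\begin{theorem}[Misiurewicz and Ziemian \cite{MZ89, MZ91}]\label{th:MZ}
Every extreme point of $\rho(F)$ is the rotation vector $\int (F-\mathrm{id})\,d\mu$ of an ergodic invariant probability $\mu$ on $\T^2$. The map $F\mapsto\rho(F)$ is upper semicontinuous on $\cH$, and it is continuous at every $F$ with $\rho(F)\in\cK$.
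\end{theorem}

\begin{theorem}[Franks \cite{F89}]\label{th:Franks}
If $m\in\Z^2$, $n\geq1$ and $m/n\in\inter\rho(F)$, then $F^n(z)=z+m$ for some $z\in\R^2$.
\end{theorem}

\begin{theorem}[Le Calvez and Tal \cite{LT}, Theorem D and Proposition E]\label{th:LT}
If $\rho(F)\in\cK$, there is $L>0$ with the following property. Let $t$ be a unit vector and $a=\max_{v\in\rho(F)}\langle v,t\rangle$. Then
$$\langle F^n(z)-z,t\rangle\leq na+L\quad\text{for all } z\in\R^2,\ n\geq0.$$
If moreover $z$ projects into the support of an invariant probability whose rotation vector $v$ satisfies $\langle v,t\rangle=a$, then also $\langle F^n(z)-z,t\rangle\geq na-L$.
\end{theorem}

We use the Nielsen--Thurston classification \cite{Th} relative to a finite set, together with the minimality of pseudo-Anosov maps in their isotopy class. For the latter in the present setting, see \cite{Ha, LM91, Bo}.

\begin{theorem}[Thurston, Handel]\label{th:NT}
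Let $F\in\cH$ lift $f$, and let $P\subset\T^2$ be a finite nonempty invariant set. Then $f$ is isotopic relative to $P$ to a homeomorphism $g$ which has finite order, or is pseudo-Anosov relative to $P$, or preserves a nonempty finite family of disjoint simple closed curves in $\T^2\sm P$, none of which bounds a disk with fewer than two points of $P$.

Let $G$ be the lift of $g$ obtained by lifting the isotopy from $F$. If $g$ is pseudo-Anosov with stretch factor $\lambda$, then $\log\lambda\leq h(F)$, and whenever $G^n(z)=z+m$ has a solution, with $n\geq1$ and $m\in\Z^2$, so does $F^n(z)=z+m$.
\end{theorem}

A flat metric on $\T^2$ will always be given by a Euclidean norm $\abs{\cdot}$ on $\R^2$, not necessarily the standard one. The following properties of quasiconformal homeomorphisms of the plane are classical (see \cite{AIM}).
\begin{enumerate}
\item[(Q1)] If $G$ is $Q$-quasiconformal, then $G^n$ is $Q^{\abs{n}}$-quasiconformal for $n\in\Z$. Moreover $G\in W^{1,\kappa}_{\mathrm{loc}}$ for some $\kappa>2$, and $\int_E\abs{DG}^2\leq Q\operatorname{area}(G(E))$ for every Borel set $E$.
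\item[(Q2)] The $Q$-quasiconformal homeomorphisms fixing two given points form a compact set for locally uniform convergence.
\item[(Q3)] If $G$ is $Q$-quasiconformal and $G(0)=0$, then $\abs{G(z)}\leq C(Q)\abs{G(z')}$ whenever $\abs{z}=\abs{z'}$.
\end{enumerate}
We also need the area inequality of \cite{MM}: if $W\subset\R^2$ is open and $\Phi\colon W\to\R^2$ is continuous and of class $W^{1,\kappa}$ with $\kappa>2$, then $\operatorname{area}(\Phi(W))\leq\int_W\abs{\det D\Phi}$.

The last result that we quote is the planar flatness theorem, with a constant which is not optimal.

\begin{theorem}[\cite{Hu}]\label{th:flat}
If a convex body $R$ contains no point of $\Z^2$, then there is $k\in\Z^2\sm\{0\}$ such that $\abs{\langle k,z-z'\rangle}\leq3$ for all $z,z'\in R$.
\end{theorem}

We now prove a covering lemma which will be used twice. The idea of counting orbits by the area of the graph of the iterates comes from Gromov \cite{Gr}.

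\begin{lemma}\label{lm:cover}
Fix a Euclidean norm and $\varepsilon>0$. There is $C>0$ such that, if $G_1=\mathrm{id},G_2,\dots,G_k\in\cH$ are $Q$-quasiconformal, then $\R^2$ is covered by the integer translates of at most $Ck^2Q$ connected open sets $W$ which satisfy $\diam G_i(W)\leq\varepsilon$ for all $i$.
\end{lemma}

\begin{proof}
Let $d(z,z')=\max_i\abs{G_i(z)-G_i(z')}$, and let $W(z,r)$ be the connected component containing $z$ of the open $d$-ball of radius $r$ about $z$. Fix $r\leq\varepsilon/6$ so small that Euclidean balls of radius $r$, and hence the sets $W(z,r)$, project injectively to $\T^2$. The function $E=\max_i\abs{DG_i}^2$ is $\Z^2$-periodic, and $\int_{\T^2}E\leq kQ\operatorname{area}(\T^2)$ by (Q1). We claim that
\begin{equation}\label{eq:energy}
\int_{W(z,r)}E\geq \frac{r^2}{6k}\quad\text{for every } z.
\end{equation}

Let $u=d(z,\cdot)$, so that $\abs{\nabla u}^2\leq E$ almost everywhere. For $0<s<r$, let $\Gamma_s$ be the boundary of the unbounded component of the complement of $\overline{W(z,s)}$. It is a continuum contained in $W(z,r)\cap\{u=s\}$, and it separates $z$ from infinity. Write $G_i^1,G_i^2$ for the coordinates of $G_i$ in an orthonormal basis. Given a point $z'\in\Gamma_s$, there are $i,j$ with $\abs{G_i^j(z')-G_i^j(z)}\geq s/\sqrt2$. Since $G_i(\Gamma_s)$ meets every half-line from $G_i(z)$, the function $G_i^j$ also takes the value $G_i^j(z)$ on $\Gamma_s$. Thus $G_i^j(\Gamma_s)$ is an interval of length at least $s/\sqrt2$.

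By Fubini's theorem, the areas of the images of $W(z,r)$ under the $2k$ maps $(u,G_i^j)$ add up to at least $r^2/(2\sqrt2)$. By the area inequality each of them is at most $\int_{W(z,r)}E$. This proves (\ref{eq:energy}).

Consequently, a family of sets $W(z_l,r)$ with disjoint projections has at most $Ck^2Q$ members. Take a maximal such family. Every $W(z,r)$ meets some $W(z_l,r)+m$ with $m\in\Z^2$, and then $z\in W(z_l,3r)+m$. So the sets $W(z_l,3r)$ are as required.
\end{proof}

\begin{lemma}\label{lm:entropy}
If $G\in\cH$ is $Q$-quasiconformal for some flat metric, then $h(G)\leq\frac12\log Q$.
\end{lemma}

\begin{proof}
Apply lemma \ref{lm:cover} to the maps $G^i$ with $\abs{i}\leq n$, which are $Q^n$-quasiconformal. It shows that, up to an error $\varepsilon$, there are at most $C(2n+1)^2Q^n$ orbit segments of length $2n+1$ in $\T^2$, where $C$ does not depend on $n$.
\end{proof}

\section{Proof of Theorem \ref{th:generic}}

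Besides theorem \ref{th:least}, we need the following statement, in which no hypothesis is made on the entropy.

\begin{theorem}\label{th:corners}
Let $F\in\cH$ with $\rho(F)\in\cK$. If two distinct corners of $\rho(F)$ are joined by a segment contained in $\partial\rho(F)$, then they are not both totally irrational.
\end{theorem}

\begin{proof}[Proof of theorem \ref{th:generic} assuming theorems \ref{th:least} and \ref{th:corners}]
Consider a convex polygon with $k\geq13$ vertices, whose $2k$ coordinates are algebraically independent over $\Q$. Such polygons are dense in $\cK$. Let $A$ be an affine map, and let $\mathbb{F}$ be the field generated by its six coefficients. If $v$ is a vertex and $A(v)$ is not totally irrational, then the coordinates of $v$ satisfy a nontrivial affine equation over $\mathbb{F}$. If this happens for $j$ vertices, the field generated by $\mathbb{F}$ and the $2k$ coordinates has transcendence degree at most $6+2k-j$. Hence $j\leq6$. Since $k\geq13$, some side of the image polygon has two totally irrational endpoints. By theorem \ref{th:corners}, no affine image of the polygon is a rotation set.

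Write the affine group as an increasing union of compact sets $\mathcal{A}_n$, and let
$$\mathcal{E}_n=\{K\in\cK : \hmin(A(K))\leq n\text{ for some }A\in\mathcal{A}_n\}.$$
By theorem \ref{th:least} each $\mathcal{E}_n$ is closed, and we have just seen that its complement is dense. The complement of $\bigcup_n\mathcal{E}_n$ is the required residual set.
\end{proof}

\subsection{Proof of theorem \ref{th:least}}

It is clear that (1) implies (2), and (3) implies (1) by lemma \ref{lm:entropy}. Assume (2). After passing to a subsequence, we have $F_n\in\cH$ such that $\rho(F_n)\to K$, and the entropies $h(F_n)$ are finite and converge to a limit not greater than $h$.

Fix three non-collinear rational points $v_1,v_2,v_3\in\inter K$. Discarding finitely many $n$, choose finite sets $S_n\subset\Q^2\cap\inter\rho(F_n)$ which contain these three points and satisfy $\conv S_n\to K$. Write each point of $S_n$ as $p/q$ with $p\in\Z^2$ and $q\geq1$ least, and use theorem \ref{th:Franks} to choose one solution of $F_n^q(z)=z+p$. Let $P_n\subset\T^2$ be the union of the resulting periodic orbits. Apply theorem \ref{th:NT} to $F_n$ and $P_n$ to obtain $g_n$ and its lift $G_n$. The maps $F_n$ and $G_n$ agree on the preimage of $P_n$. The first claim is essentially in \cite{LM91}.

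\begin{claim}\label{cl:pA}
The map $g_n$ is pseudo-Anosov relative to $P_n$, and $\rho(G_n)\to K$.
\end{claim}

\begin{proof}
Since $S_n\subset\rho(G_n)$, this rotation set is not contained in a line. So $g_n$ does not have finite order, and no iterate of $g_n$ preserves an essential simple closed curve of $\T^2$. If $g_n$ is not pseudo-Anosov, it therefore preserves a family of curves which all bound disks, and it permutes the maximal ones among these disks. Let $\Delta$ be a maximal disk and $j$ its least period. Then $G_n^j$ sends a lift of $\Delta$ to its translate by some $m\in\Z^2$, so all points of $P_n\cap\Delta$ have rotation vector $m/j$. They thus belong to a single one of the chosen orbits. The period of this orbit is the least denominator of $m/j$, so it divides $j$. Hence $\Delta$ contains at most one point of $P_n$, a contradiction.

By theorems \ref{th:Franks} and \ref{th:NT}, every rational point of $\inter\rho(G_n)$ belongs to $\rho(F_n)$. Therefore $\conv S_n\subset\rho(G_n)\subset\rho(F_n)$, and the claim follows.
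\end{proof}

Let $\lambda_n$ be the stretch factor of $g_n$. The two invariant measured foliations define a conformal structure on the closed surface $\T^2$. Outside a finite set, $g_n$ has derivative $\pm\operatorname{diag}(\lambda_n,\lambda_n^{-1})$ in the natural charts, so it is $Q_n$-quasiconformal with
$$Q_n=\lambda_n^2\leq e^{2h(F_n)}.$$
By uniformization, after conjugating $G_n$ in $\cH$ we may assume that this structure is given by a Euclidean norm $\abs{\cdot}_n$ for which $\T^2$ has area one. Let $Q=\sup_nQ_n<\infty$.

\begin{claim}\label{cl:systole}
The numbers $\varepsilon_n=\min\{\abs{e}_n : e\in\Z^2\sm\{0\}\}$ are bounded away from zero.
\end{claim}

\begin{proof}
Fix $q\geq1$ such that $qv_i\in4\Z^2$ for $i=1,2,3$. Let $e$ attain the minimum, and put $y(z)=\det(e,z)$. Since $e$ is primitive, $y(\Z^2)=\Z$. The cylinder $\R^2/\Z e$, with the norm $\abs{\cdot}_n$, is conformally equivalent to $\C\sm\{0\}$ by a map of modulus $\exp(2\pi y/\varepsilon_n^2)$. The map $G_n^q$ induces a $Q^q$-quasiconformal homeomorphism of the cylinder which fixes both ends. By (Q3), the oscillation of $y$ on the image of any circle $\{y=\text{const}\}$ is at most $C\varepsilon_n^2$, with $C$ independent of $n$.

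As the $v_i$ are not collinear, there are $i,j$ with $y(qv_i)\geq y(qv_j)+4$. Take points with $G_n^q(z)=z+qv_i$ and $G_n^q(z')=z'+qv_j$, translated so that $y(z)<y(z')\leq y(z)+1$. Then $y(G_n^q(z))\geq y(G_n^q(z'))+3$. If $C\varepsilon_n^2\leq1$, the image of the circle through $z$ lies entirely above the image of the circle through $z'$. This is impossible for a homeomorphism which fixes the ends. So $C\varepsilon_n^2>1$.
\end{proof}

\begin{claim}\label{cl:marking}
The norms $\abs{\cdot}_n$ lie in a compact set of Euclidean norms.
\end{claim}

\begin{proof}
By claim \ref{cl:systole} and Mahler's compactness criterion, there are $A_n\in\mathrm{SL}(2,\Z)$ such that the norms $z\mapsto\abs{A_n^{-1}z}_n$ lie in a compact set. The maps $H_n=A_nG_nA_n^{-1}\in\cH$ then have uniformly bounded dilatation for the standard norm. Each $H_n-H_n(0)$ fixes $\Z^2$ pointwise. By (Q2), the periodic functions $H_n-\mathrm{id}$ have uniformly bounded oscillation. So the sets $\rho(H_n)=A_n\rho(G_n)$ have uniformly bounded diameter. Since $\rho(G_n)$ contains $v_1,v_2,v_3$, the matrices $A_n$ are bounded, which proves the claim.
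\end{proof}

By claim \ref{cl:marking} and (Q2), we may assume that $\abs{\cdot}_n$ converges to a Euclidean norm $\abs{\cdot}$, and that $G_n-G_n(0)$ converges in $\cH$. The vectors $G_n(0)$ are bounded, because $\rho(G_n)\to K$ and $\rho(G_n)$ is contained in the convex hull of the values of $G_n-\mathrm{id}$. So we may assume that $G_n\to G\in\cH$.

For each $Q'>e^{2h}$, the maps $G_n$ with $n$ large are $Q'$-quasiconformal for $\abs{\cdot}$. Hence $G$ is $e^{2h}$-quasiconformal for this norm. By claim \ref{cl:pA} and upper semicontinuity, $K\subset\rho(G)$. In particular $\rho(G)\in\cK$, so $\rho$ is continuous at $G$ by theorem \ref{th:MZ}, and $\rho(G)=K$. This proves (3). The last sentence of the theorem follows from the equivalence of (1) and (2). \qed

\subsection{Levels and passages}\label{se:levels}

Fix $F\in\cH$ with $K=\rho(F)\in\cK$, and let $L$ be given by theorem \ref{th:LT}. Let $t$ be a unit vector. We use orthonormal linear coordinates $x(z),y(z)$ with $y(z)=\langle z,t\rangle$, and we put $a=\max_Ky$. The constants below depend on $F$ but not on $t$.

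We begin with a construction of a kind which is customary in the presence of bounded deviations (compare \cite{Ja}). For $s\in\R$ let
$$U_s=\bigcup_{n\geq0}F^n(\{y<s-na\}).$$
This set is open and connected, and $\{y<s\}\subset U_s\subset\{y<s+L\}$. Let $V_s$ be the connected component of $\R^2\sm U_s$ that contains $\{y\geq s+L\}$, and let $\Omega_s=\R^2\sm V_s$. The open set $\Omega_s$ is connected because $U_s$ is, and it is simply connected because $V_s$ is connected and unbounded. The sets $\Omega_s$ increase with $s$, and $\Omega_s+m=\Omega_{s+y(m)}$ for $m\in\Z^2$.

Since $F(U_s)\subset U_{s+a}$, the connected set $F^{-1}(V_{s+a})$ is disjoint from $U_s$. It meets $V_s$, so it is contained in $V_s$. In other words,
\begin{equation}\label{eq:forward}
F(\Omega_s)\subset\Omega_{s+a}.
\end{equation}
Define the \emph{level} of a point by $\varphi(z)=\sup\{s : z\in V_s\}$. Thus $z\in\Omega_s$ if $\varphi(z)<s$, and $z\notin\Omega_s$ if $\varphi(z)>s$. The function $\varphi$ is Borel, and
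\begin{equation}\label{eq:level}
y-L\leq\varphi\leq y,\qquad \varphi(z+m)=\varphi(z)+y(m),\qquad \varphi(F(z))\leq\varphi(z)+a.
\end{equation}

Next we construct a curve all of whose points at moderate height have recently lost level. Fix a lift $z_*$ of a periodic point whose rotation vector lies in $\inter K$, at distance $r_*$ from $\partial K$. Fix a multiple $\ell$ of its period with $\ell r_*\geq L+20$. After an integer translation, $z_*$ is within distance $1$ of $(L+6-\ell a)t$. Let $R=\{z_*+\tau t:\tau\geq0\}$. Then
\begin{equation}\label{eq:ray}
y+\ell a\geq L+5\ \text{ on } R,\qquad\text{and}\qquad y(F^\ell(z_*))\leq L+7-\ell r_*<-10.
\end{equation}
Let $o$ be the last point of $F^\ell(R)$ on the line $\{y=-10\}$, and let $\gamma$ be the part of $F^\ell(R)$ that starts at $o$. On $\gamma$ we have $\abs{x}\leq B$, where $B=1+\ell\norm{F-\mathrm{id}}_\infty$. The set $\{y>-10\}\sm\gamma$ has two components. We call \emph{left side} the one containing the points with $x<-B$, and \emph{right side} the other one.

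For $\abs{s}\leq2$, let $\Theta_s=F^\ell(\Omega_{s-\ell a})$. This set is open and connected, $y$ is unbounded below on it, and $\Theta_s\subset\Omega_s$ by (\ref{eq:forward}). By (\ref{eq:ray}) we have $R\subset V_{s-\ell a}$, so $\Theta_s\cap\gamma=\emptyset$.

A \emph{ray} of a simply connected domain $D\subset\R^2$ is a proper embedding of $[0,\infty)$ in $D$. Since $D$ is an oriented topological plane, three rays with disjoint tails have a cyclic order. This order depends only on the tails, and is preserved by orientation-preserving homeomorphisms between domains. If three rays meet only at a common initial point, it is their cyclic order around that point. We orient $\R^2$ by the coordinates $(x,y)$.

\begin{lemma}\label{lm:tripod}
Let $\abs{s}\leq2$, and let $D$ be a simply connected domain containing $\Omega_s$. Let $\sigma_0,\sigma_1,\sigma_2$ be rays of $D$ such that $y\to-\infty$ along $\sigma_0$, the ray $\sigma_1$ lies in the right side, the ray $\sigma_2$ lies in the left side, and both $\sigma_1$ and $\sigma_2$ start in $\Theta_s$. Then $(\sigma_0,\sigma_1,\sigma_2)$ is in counterclockwise order.
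\end{lemma}

\begin{proof}
Note that $\{y\leq-10\}\subset D$. Join the initial point of $\sigma_1$ to the line $\{y=-10\}$ by a path in $\Theta_s$, stopped when it first meets the line. This path avoids $\gamma$. So it stays in the right side until it ends, at a point of the line to the right of $o$. The union of $\sigma_1$, this path, and the segment from its endpoint to $o$ contains a ray which leaves $o$ horizontally to the right and shares a tail with $\sigma_1$. In the same way we obtain a ray which leaves $o$ horizontally to the left and shares a tail with $\sigma_2$. Finally, there is a ray from $o$ which otherwise lies in $\{y<-10\}$ and shares a tail with $\sigma_0$. These three rays meet only at $o$, and the order down, right, left is counterclockwise.
\end{proof}

Now fix $p\in\Z^2$ and $q\geq1$ such that
\begin{equation}\label{eq:drift}
\abs{qa-y(p)}\leq1,
\end{equation}
and let $G=F^q-p$. For $\abs{s}\leq1$ and $0<\delta\leq1$, say that $z$ is \emph{$(s,\delta)$-neutral} if
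$$\abs{\varphi(F^j(z))-ja-s}\leq\delta\quad\text{for } -\ell\leq j\leq q.$$
Say that a connected open set $W$ is \emph{small} if $\diam F^j(W)\leq1$ for $j\in\{-\ell,0,q-\ell,q\}$.

If $z$ is $(s,\delta)$-neutral and $z'\in\{z,G(z)\}$, then (\ref{eq:level}) and (\ref{eq:drift}) give $y(z')\geq-3$ and $y(F^{-\ell}(z'))+\ell a\leq L+3$. Comparing with (\ref{eq:ray}), we see that if a small set $W$ contains a neutral point, then each of $W$ and $G(W)$ is contained in one of the two sides. In particular $z$ and $G(z)$ each belong to a side.

An $(s,\delta)$-neutral point $z$ is a \emph{rightward $(s,\delta)$-passage} if $z$ is in the left side and $G(z)$ is in the right side. \emph{Leftward} passages are defined symmetrically.

\begin{lemma}\label{lm:interleave}
Let $s_1,s_2\in[-1,1]$ with $s_2-s_1>2\delta$. There are no small sets $W,W'$ such that, for both $i=1$ and $i=2$, the set $W$ contains a rightward $(s_i,\delta)$-passage and $W'$ contains a leftward $(s_i,\delta)$-passage.
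\end{lemma}

\begin{proof}
Suppose that there are. Let $s=(s_1+s_2)/2$ and $s'=s+qa-y(p)$, so that $\abs{s'}\leq2$. The simply connected domain $D=G^{-1}(\Omega_{s'})$ contains $\Omega_s$, by (\ref{eq:forward}). Let $z_1,z_2\in W$ be the two rightward passages. Neutrality gives
$$\varphi(F^{-\ell}(z_1))<s-\ell a,\qquad \varphi(F^{-\ell}(G(z_1)))<s'-\ell a,\qquad \varphi(G(z_2))>s'.$$
Thus $z_1\in\Theta_s$, $G(z_1)\in\Theta_{s'}$ and $z_2\notin D$. Following an arc in $W$ from $z_1$ to $z_2$ until it first leaves $D$, we obtain a ray $\sigma\subset W$ of $D$. It starts in $\Theta_s$ and lies in the left side, while the ray $G(\sigma)$ of $\Omega_{s'}$ starts in $\Theta_{s'}$ and lies in the right side. In the same way $W'$ contains a ray $\sigma'$ of $D$ with these properties, the two sides being exchanged.

Let $\sigma_0=\{o-\tau t:\tau\geq0\}$. By lemma \ref{lm:tripod} in $D$, the triple $(\sigma_0,\sigma',\sigma)$ is in counterclockwise order. By the same lemma in $\Omega_{s'}$, so is $(G(\sigma_0),G(\sigma),G(\sigma'))$. This is impossible, since $G\colon D\to\Omega_{s'}$ preserves orientation.
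\end{proof}

By compactness, $\R^2$ is covered by the integer translates of finitely many small sets. Let $N(q)$ be the least number of sets needed. It depends neither on $t$ nor on $p$.

\begin{proposition}\label{pr:count}
There is $C_0>0$, depending only on $F$, with the following property. If for every $s\in[-1,1]$ there are both a rightward and a leftward $(s,\delta)$-passage, then
$$\delta^{-1}\leq C_0\,(1+\norm{G-\mathrm{id}}_\infty)^2\,N(q)^2.$$
\end{proposition}

\begin{proof}
Every passage lies in the rectangle given by $\abs{x}\leq B+\norm{G-\mathrm{id}}_\infty$ and $-2\leq y\leq L+2$. Small sets have diameter at most $1$, so this rectangle is covered by $M\leq C(1+\norm{G-\mathrm{id}}_\infty)N(q)$ small sets, where $C$ depends only on $B$ and $L$. To each of the numbers $s=-1+3j\delta\in[-1,1]$, with $j=0,1,\dots$, assign a pair of these sets which contain, respectively, a rightward and a leftward $(s,\delta)$-passage. By lemma \ref{lm:interleave} the assignment is injective. Hence $2/(3\delta)\leq M^2$.
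\end{proof}

\subsection{Proof of theorem \ref{th:corners}}

Suppose that $v_1,v_2$ are totally irrational corners joined by a segment of $\partial K$. Let $t$ be the outer unit normal of this segment, so that $y(v_1)=y(v_2)=a$, and assume that $x(v_1)>x(v_2)$. By theorem \ref{th:MZ} there is an invariant probability $\mu_i$ with rotation vector $v_i$. Let $X_i\subset\R^2$ be the preimage of its support. Applying theorem \ref{th:LT} to two supporting lines at each corner, we find $L'$ such that
\begin{equation}\label{eq:bounded}
\norm{F^n(z)-z-nv_i}\leq L'\quad\text{for all } z\in X_i,\ n\geq0.
\end{equation}

By (\ref{eq:level}), the function $\varphi+a-\varphi\circ F$ is nonnegative and $\Z^2$-periodic. Since $\varphi-y$ is bounded and periodic, its integral for $\mu_i$ equals $a-y(v_i)=0$. So it vanishes $\mu_i$-almost everywhere, and there is $z_i\in X_i$ with $\varphi(F^n(z_i))=\varphi(z_i)+na$ for all $n\in\Z$.

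Choose $q$ with $q(x(v_1)-x(v_2))/2>2B+3L'+4$, and $p\in\Z^2$ within distance $1$ of $q(v_1+v_2)/2$. Then (\ref{eq:drift}) holds. Let $s\in[-1,1]$ and $0<\delta\leq1$. As $v_1$ is totally irrational, there are $n\in\N$ and $m\in\Z^2$ such that
$$\abs{\varphi(z_1)+y(nv_1+m)-s}\leq\delta\quad\text{and}\quad\abs{x(z_1+nv_1+m)+B+L'+2}\leq1.$$
The point $z=F^n(z_1)+m\in X_1$ is then $(s,\delta)$-neutral. By (\ref{eq:bounded}) we have $-B-2L'-3\leq x(z)<-B$, and
$$x(G(z))\geq x(z)+q(x(v_1)-x(v_2))/2-L'-1>B.$$
So $z$ is a rightward $(s,\delta)$-passage. Symmetrically, $v_2$ provides a leftward one. Since $p$ and $q$ are fixed and $\delta$ is arbitrarily small, this contradicts proposition \ref{pr:count}. \qed

\section{Proof of Theorem \ref{th:liouville}}

We first deduce the corollary.

\begin{proof}[Proof of corollary \ref{co:disks} assuming theorem \ref{th:liouville}]
Let $K\in\cK$, and choose $w\in\partial K$ which is not a corner. The rigid motions $A$ for which $A(w)$ is rational and the tangent at $A(w)$ has irrational slope are dense. For them $\hmin(A(K))=\infty$, by theorem \ref{th:liouville}(1). The sets $\{A:\hmin(A(K))\leq n\}$ are closed by theorem \ref{th:least}, so they are nowhere dense. This proves (1).

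If $K$ is strictly convex, distinct boundary points have distinct outer normals. So $w$ can be chosen with a tangent of irrational slope, and the same argument applies to translations alone. This proves (2).

For (3), take $w=(\beta,0)$ and $t=(1,\sqrt2)/\sqrt3$. Since $\sqrt2$ is a quadratic irrational, there is $c>0$ with $\abs{\langle m,t\rangle}\geq c/\norm{m}$ for all $m\in\Z^2\sm\{0\}$. Theorem \ref{th:liouville}(2) would give $\norm{w-p/q}\geq c^2e^{-4Cq}$ for all $p$ and $q$. But for $q=a_k$ the $k$-th partial sum of $\beta$ gives $\norm{w-p/q}\leq2\cdot2^{-q^2}$, a contradiction for large $k$.
\end{proof}

We now prove theorem \ref{th:liouville}. By theorem \ref{th:least} we may assume that $K=\rho(F)$ where $F$ is quasiconformal for some flat metric, and hence for the standard one. We take $t$ to be the outer normal at $w$ and use the notation of section \ref{se:levels}, so that $y(w)=a$. In what follows, $C_1$ and $C_2$ depend only on $F$.

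Let $v=p/q$ and $\eta=\norm{w-v}$. We may assume that $\eta\leq1$, since otherwise $m=(1,0)$ satisfies (2) for $C$ large, as $r\leq\diam K$. By lemma \ref{lm:cover} and (Q1),
$$N(q)\leq e^{C_1q},\qquad\text{and also}\qquad \norm{F^q-p-\mathrm{id}}_\infty\leq C_1q.$$
Let $\delta=e^{-C_2q}$. We choose $C_2$ so large that, for every $q\geq1$,
\begin{equation}\label{eq:delta}
5\delta\leq1,\qquad (5\delta)^{-1}>C_0(1+C_1q)^2e^{2C_1q},\qquad (\delta\diam K)^{-1}\geq q+\ell.
\end{equation}
Call a number $\Lambda>B+1$ \emph{admissible} if there is a multiple $n\geq\ell$ of $q$ such that $n\eta\leq\delta$ and
\begin{equation}\label{eq:inside}
w+u/n\in\inter K\quad\text{whenever } \abs{x(u)}\leq4\Lambda\text{ and } -2\delta\leq y(u)\leq-\delta.
\end{equation}

\begin{claim}\label{cl:admissible}
If $\Lambda$ is admissible, there is $m\in\Z^2$ with $0<\norm{m}\leq3/\delta$ and $\abs{\langle m,t\rangle}\leq3/\Lambda$.
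\end{claim}

\begin{proof}
Call \emph{box} any translate of the rectangle $\{0\leq x\leq\Lambda,\ 0\leq y\leq\delta\}$. If some box contains no point of $\Z^2$, theorem \ref{th:flat} gives $k\in\Z^2\sm\{0\}$ with $\Lambda\abs{x(k)}+\delta\abs{y(k)}\leq3$, and rotating $k$ by a right angle gives the required vector. So assume for contradiction that every box meets $\Z^2$. Let $n$ be as in the definition of admissibility. Note that (\ref{eq:drift}) holds, because $\abs{qa-y(p)}\leq q\eta\leq\delta$.

There is $b\in\Z^2$ such that $u=b-nw$ satisfies $3\Lambda\leq x(u)\leq4\Lambda$ and $-2\delta\leq y(u)\leq-\delta$. By (\ref{eq:inside}) and theorem \ref{th:Franks}, there is $z$ with $F^n(z)=z+b$. Let $s\in[-1,1]$. Since every box meets $\Z^2$, after an integer translation of $z$ we have
$$s\leq\varphi(z)\leq s+\delta\quad\text{and}\quad-2\Lambda\leq x(z)\leq-\Lambda.$$
By (\ref{eq:level}), the sequence $\psi_j=\varphi(F^j(z))-ja$ is nonincreasing, and $\psi_{j+n}=\psi_j+y(u)$. Hence $\abs{\psi_j-s}\leq4\delta$ for $-n\leq j\leq2n$.

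Let $z_i=G^i(z)$ for $0\leq i\leq n/q$. Then
$$\varphi(F^j(z_i))-ja=\psi_{iq+j}+iq(a-y(v)),$$
and the last term has absolute value at most $n\eta\leq\delta$. So every $z_i$ is $(s,5\delta)$-neutral, and in particular it lies in one of the two sides. The point $z_0$ is in the left side. The point $z_{n/q}=z+u+n(w-v)$ satisfies $x(z_{n/q})\geq\Lambda-1>B$, so it is in the right side. Therefore some $z_i$ is a rightward $(s,5\delta)$-passage.

Reversing the sign of $x$ in the choices of $b$ and $z$ gives a leftward $(s,5\delta)$-passage. Since $s$ was arbitrary, proposition \ref{pr:count} contradicts (\ref{eq:delta}).
\end{proof}

Suppose first that $\eta=0$. As $w$ has a unique supporting line, the open sets $n(\inter K-w)$ increase with $n$ to the half-plane $\{y<0\}$. So every $\Lambda>B+1$ is admissible. There are finitely many integer vectors with $\norm{m}\leq3/\delta$, and letting $\Lambda\to\infty$ in claim \ref{cl:admissible} we find a nonzero one with $\langle m,t\rangle=0$. This proves (1), and also (2) when $\eta=0$.

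Suppose now that $\eta>0$ and that $w$ lies in a disk of radius $r$ contained in $K$. This disk is centered at $w-rt$. Let
$$\Lambda=\delta\left(\frac{r}{10\eta}\right)^{1/2}.$$
If $\Lambda\leq B+1$, then $m=(1,0)$ satisfies $\abs{\langle m,t\rangle}\leq(B+1)/\Lambda$, which gives (2). Otherwise $\Lambda>B+1\geq2$, and by (\ref{eq:delta}) there is a multiple $n\geq\ell$ of $q$ such that
$$\frac{9\Lambda^2}{r\delta}\leq n\leq\frac{10\Lambda^2}{r\delta}=\frac{\delta}{\eta}.$$
For $u$ as in (\ref{eq:inside}) we have
$$\norm{u}^2\leq16\Lambda^2+4\delta^2<18\Lambda^2\leq2nr\abs{y(u)},$$
which means that $w+u/n$ lies in the interior of the disk. So $\Lambda$ is admissible, and claim \ref{cl:admissible} gives $m\in\Z^2$ with
$$0<\norm{m}\leq3e^{C_2q}\quad\text{and}\quad\abs{\langle m,t\rangle}\leq3\sqrt{10}\,e^{C_2q}(\eta/r)^{1/2}.$$
This proves (2), and completes the proof of the theorem. \qed

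\end{document}
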